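# Positivity of the Wang–Yau energy without admissibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Wang–Yau quasi-local energy of an untrapped sphere is nonnegative for every reference embedding with convex shadow, and vanishes only for flat data. This removes the two admissibility conditions that refer to a solution of Jang's equation in the interior. The proof uses neither an asymptotically flat extension nor the positive mass theorem, so it also answers Schoen's question on a quasi-local proof of positivity. We then show that convexity cannot be dropped, which answers a question of Miao, Shi and Tam about general domains in ℝ³.

## 1. Introduction

Let $(\Omega,g,k)$ be a smooth, compact, connected, oriented three-dimensional initial data set satisfying the dominant energy condition
$$\tfrac12\big(R_g+(\operatorname{tr}k)^2-|k|^2\big)\ge|\operatorname{div}k-d\operatorname{tr}k|.$$
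On $\partial\Omega$ let $\nu$ be the outward normal, $\gamma$ the induced metric, $H$ the mean curvature, $P=\operatorname{tr}_\gamma k$ and $\alpha=k(\nu,\cdot)$. We assume the boundary is untrapped: $H>|P|$.

Let $\Sigma$ be a boundary component. A function $\tau$ on $\Sigma$ has *convex shadow* if $\hat\gamma=\gamma+d\tau^2$ has positive Gauss curvature. By Nirenberg and Pogorelov, $\hat\gamma$ is then the metric of a convex surface $\hat\Sigma\subset\mathbb R^3$, unique up to congruence. The graph of $\tau$ over $\hat\Sigma$ is an isometric copy of $(\Sigma,\gamma)$ in $\mathbb R^{3,1}$. Let $\mathcal R(\tau)$ be the total mean curvature of $\hat\Sigma$, and put $N=\sqrt{1+|\nabla\tau|^2}$. The Wang–Yau energy [WY] is given by
$$8\pi E(\Sigma,\tau)=\mathcal R(\tau)-\int_\Sigma\Big(\alpha(\nabla\tau)+\min_{\theta\in\mathbb R}\big[N(H\cosh\theta+P\sinh\theta)-\theta\Delta\tau\big]\Big).$$
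For $\tau=0$ this is the Liu–Yau mass. If also $k=0$, it is the Brown–York mass.

### Previous results

Shi and Tam [ST1] proved positivity of the Brown–York mass, and Liu and Yau [LY] proved positivity of theirs. Miao, Shi and Tam [MST] showed that the Liu–Yau mass is typically strictly positive even in Minkowski space, so nonconstant $\tau$ are needed. Wang and Yau [WY] proved $E(\Sigma,\tau)\ge0$ for *admissible* $\tau$, meaning:

1. $\tau$ has convex shadow;
2. Jang's equation has a solution $f$ on $\Omega$ with boundary value $\tau$;
3. the generalized mean curvature $N(H\cosh\theta+P\sinh\theta)+(\alpha+d\theta)(\nabla\tau)$ is positive, where $\sinh\theta=-\partial_\nu f/N$.

Condition (2) was relaxed to allow blow-up by Alaee, Khuri and Yau [AKY1] and by Chow [C]. Both retain (3); see also the discussion in [ZAY, §3].

Condition (3) is not a condition on the boundary data, and it fails in simple examples. On a round hemisphere with $k=0$, take $\tau=sz$ with $z$ a first spherical harmonic and $s$ small. The expression in (3) is $-\kappa s^2|\nabla z|^2+o(s^2)$ with $\kappa>0$. So it is also negative somewhere for slightly smaller geodesic balls, which are untrapped.

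All these proofs attach an asymptotically flat end. Schoen asked for a proof that uses only the compact region. Mondal and Yau [MY] record this problem as open and solve it for a perturbative class of data. A different mass, defined with null observers, has such a proof [AKY2].

### New results

**Theorem A.** *For every $\tau$ with convex shadow, $E(\Sigma,\tau)\ge0$. If equality holds for one such $\tau$, then $(\Omega,g,k)$ is locally isometric to a spacelike hypersurface of $\mathbb R^{3,1}$ with second fundamental form $k$.*

Thus the Wang–Yau mass can be defined as an infimum over a class of observers determined by $\gamma$ alone. The reference surface need not have spacelike mean curvature vector.

The remaining convexity hypothesis is necessary. The introduction of [MST] asks whether the Euclidean metric maximizes total boundary mean curvature on general domains in $\mathbb R^3$.

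**Theorem B.** *Let $\Omega\subset\mathbb R^3$ be a smooth bounded connected domain that is not convex. There are scalar-flat metrics on $\Omega$, arbitrarily $C^\infty$-close to the Euclidean metric, with the same boundary metric and strictly larger total boundary mean curvature.*

Together with [ST1, ST2], this shows that the Shi–Tam inequality holds for a strictly mean-convex domain in $\mathbb R^3$ exactly when the domain is convex.

### Method

Witten's identity reduces Theorem A to an inequality on the sphere, Theorem C below. We encode that inequality in a nonlinear functional of spinors on $\Sigma$ and move $\hat\Sigma$ through its parallel surfaces. The reference term $\mathcal R$ grows at rate $8\pi$. The main estimate says that the functional grows at least as fast at every critical point, up to an arbitrarily small error. A linking argument carries the energy to the nearly round regime, where it can be estimated explicitly.

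The use of parallel surfaces comes from [ST1]. The linking argument is in the spirit of Rabinowitz's saddle point theorem. The computations in §4 are modelled on the spinorial Weierstrass representation of surfaces.

## 2. Reduction to an inequality on the sphere

On an oriented Riemannian 2-sphere with canonical bundle $\mathsf K$, write $D=\nabla_1-i\nabla_2$ and $\bar D=\nabla_1+i\nabla_2$ in oriented orthonormal frames. These map sections of $\mathsf K^s$ to sections of $\mathsf K^{s+1}$ and $\mathsf K^{s-1}$. The metric identifies $\overline{\mathsf K^s}$ with $\mathsf K^{-s}$. On $\mathsf K^{1/2}$, $\bar D$ is the chiral Dirac operator, and it is invertible.

For smooth positive functions $a,b$, consider the condition
$$\int\frac{|\bar D\varphi|^2}{b}\ge\int a|\varphi|^2\qquad\text{for all sections }\varphi\text{ of }\mathsf K^{1/2},\tag{S}$$
and put
$$\mathcal H(a,b,\tau)=\int\min_{\theta\in\mathbb R}\big[N(ae^\theta+be^{-\theta})+\theta\Delta\tau\big].$$

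**Theorem C.** *If (S) holds on $(S^2,\gamma)$ and $\tau$ has convex shadow, then $\mathcal H(a,b,\tau)\le\mathcal R(\tau)$.*

To deduce the inequality in Theorem A, write $\alpha=d\vartheta+*d\vartheta'$ on $\Sigma$ and set
$$a=\tfrac12(H+P)e^{-\vartheta},\qquad b=\tfrac12(H-P)e^{\vartheta}.$$
Then $8\pi E(\Sigma,\tau)=\mathcal R(-\tau)-\mathcal H(a,b,-\tau)$. So it suffices to prove the next lemma, a variant of the boundary Dirac estimates of Hijazi–Montiel [HM] and Raulot [R].

**Lemma 1.** *These $a,b$ satisfy (S). If two linearly independent sections give equality in (S), the rigidity conclusion of Theorem A holds.*

*Proof.* On the rank-two spinor bundle of $\Omega$, use Hermitian Clifford multiplication, so that $X\cdot X\cdot\psi=|X|^2\psi$. Let $\tilde\nabla_X=\nabla_X+\frac12k(X)\cdot$ be the spacetime spin connection and $\mathcal D=\sum e_i\cdot\tilde\nabla_{e_i}$. On the boundary, let $\psi_\pm$ be the components of $\psi$ in the $\pm1$ eigenspaces of $\nu\cdot$. Witten's identity [W] and the energy condition give
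$$\int_\Omega|\tilde\nabla\psi|^2-|\mathcal D\psi|^2\le\int_{\partial\Omega}2\operatorname{Re}\langle\mathcal D_\alpha\psi_+,\psi_-\rangle-\frac{H+P}2|\psi_+|^2-\frac{H-P}2|\psi_-|^2,\tag{1}$$
where $\mathcal D_\alpha=\sum_{A=1,2} e_A\cdot(\nabla^{\partial\Omega}_A+\frac12\alpha_A)$.

Prescribing $\psi_+$ is an elliptic boundary condition for $\mathcal D$ (the MIT condition). By (1) the kernel is zero. The adjoint problem replaces $k$ by $-k$ and imposes $\psi_-=0$, so its kernel is also zero. We may therefore solve $\mathcal D\psi=0$ with $\psi_+$ arbitrary on $\Sigma$ and zero on the other components. Completing the square in (1) gives
$$\int_\Omega|\tilde\nabla\psi|^2\le\int_\Sigma\frac{2|\mathcal D_\alpha\psi_+|^2}{H-P}-\frac{H+P}2|\psi_+|^2.$$
With $\varphi=e^{(\vartheta\pm i\vartheta')/2}\psi_+$, the sign depending on orientation, the right side is $\int|\bar D\varphi|^2/b-a|\varphi|^2$. This proves (S).

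Two independent equality cases give a $\tilde\nabla$-parallel frame. Then $\tilde\nabla$ is flat, which means that $(g,k)$ satisfies the Gauss and Codazzi equations of $\mathbb R^{3,1}$. ∎

Sections 3–5 prove Theorem C. Both sides of its inequality are continuous in the data; for $\mathcal R$, see [MST, Lemma 5.1]. Perturbing $\tau$ and slightly shrinking $a,b$, we may assume:

*$\tau$ is a Morse function, and (S) holds for $(\varkappa^2a,\varkappa^2b)$ for some constant $\varkappa>1$.*

## 3. A family of functionals

### The reference family

Let $\hat\gamma_t$ and $\hat A_t=\frac12\partial_t\hat\gamma_t>0$ be the fundamental forms of the outer parallel surface of $\hat\Sigma$ at distance $t\ge0$. Put $\gamma_t=\hat\gamma_t-d\tau^2\ge\gamma$.

The metrics $(1+t)^{-2}\gamma_t$ depend smoothly on $(1+t)^{-1}\in[0,1]$, and the metric at $t=\infty$ is a unit round metric. By uniformization with parameters, we can pull everything back by diffeomorphisms so that
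$$\gamma_t=\rho_t^2g_0,\qquad\rho_t=t+O(1),\qquad\tau_t=O(1)$$
in every $C^k$ norm, where $g_0$ is the unit round metric. Let $U=U_t$ be the generating vector field. Then $\dot\tau=U\tau$ and $\dot\gamma=2\hat A+\mathcal L_U\gamma$.

**Until §6, all norms, operators and integrals refer to $g_0$.** We usually omit the index $t$. Put
$$N=\sqrt{\rho^2+|\nabla\tau|^2},\qquad q=\Delta\tau,\qquad M=\sup_{t\ge0}\max|q_t|<\infty.$$
Replace $(a,b)$ by $(\rho_0a,\rho_0b)$. Then (S) and the formula for $\mathcal H$ hold unchanged at $t=0$.

Let $\mathbb A=\rho^{-2}\hat A$ and define
$$h=\operatorname{tr}\mathbb A,\qquad\mu=\tfrac12(\mathbb A_{11}-\mathbb A_{22})+i\mathbb A_{12},\qquad m=Nh\rho,\qquad J=\frac{\rho^3}{N}\Big(\frac{h^2}4-|\mu|^2\Big).$$
Here $J$ is the density of the curvature form of $\hat\gamma_t$. So $\int J=4\pi$, and $J$ has a positive lower bound independent of $t$. Regard $U$ also as the section $U^1+iU^2$ of $\mathsf K^{-1}$. Differentiating $\gamma_t=\rho^2g_0$ and $N^2dA_{g_0}=(1+|d\tau|_\gamma^2)dA_\gamma$ gives
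$$\bar DU=-2\mu,\qquad\frac{\dot N}N=\frac{h\rho^2-2\operatorname{Re}\mu(D\tau)^2}{2N^2}+U\log N+\tfrac12\operatorname{div}U.\tag{2}$$
Steiner's formula gives $\int\rho_T^2\le4\pi T^2+\mathcal RT+O(1)$, where $\mathcal R=\mathcal R(\tau)$. By Cauchy–Schwarz,
$$2\int N_T\le\mathcal R+8\pi T+O(1/T).\tag{3}$$

Fix a constant $c$ with
$$0<c\le1,\qquad c\le\min\sqrt{ab},\qquad c^2/4<\inf_{t\ge0}\min J_t.$$

### Killing spinors

A dot now denotes the complex *bilinear* product. In a stereographic coordinate $z$, consider the sections
$$\mathbf e=\frac{\sqrt2\,(1,\bar z)}{1+|z|^2}\,dz^{1/2},\qquad\mathbf e'=\frac{\sqrt2\,(-\bar z,1)}{1+|z|^2}\,dz^{1/2}$$
of $\mathsf K^{1/2}\otimes\mathbb C^2$. They are globally smooth, have unit length, and satisfy
$$\mathbf e\cdot\mathbf e'=0,\qquad D\mathbf e=D\mathbf e'=0,\qquad\bar D\mathbf e=\bar{\mathbf e}',\qquad\bar D\mathbf e'=-\bar{\mathbf e}.$$
On $\mathsf K^{1/2}$ we have $D\bar D-\bar DD=-1$, and hence $\|\bar D\varphi\|_2^2=\|D\varphi\|_2^2+\|\varphi\|_2^2$.

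### The functional

Let $\Psi=(\varphi,\chi)$ be a pair of sections of $\mathsf K^{1/2}\otimes\mathbb C^2$. For a small parameter $\varepsilon=e^{-L}$, put
$$X=|\varphi|^2+\varepsilon,\quad Y=|\chi|^2+\varepsilon,\quad n=\sqrt{XY},\quad\theta=\tfrac12\log\frac XY,\quad v=\log\frac nN.$$
Let $s(v)=\min\{1,\max\{-v,0\}\}$ and $f(v)=\int_v^0s\ge0$. For $C>0$ we will use the elementary bound
$$\Lambda f(v)-C|v|\ge-C^2/(2\Lambda)\qquad(v\le0,\ \Lambda\ge C).\tag{4}$$
Define
$$S_t(\Psi)=Q(\Psi)+\int W_t,\qquad Q(\Psi)=2\operatorname{Re}\int\chi\cdot\bar D\varphi,$$
$$W_t=q\theta+\Lambda mf(v)-c(n-N)+\sqrt{\varepsilon X}+\sqrt{\varepsilon Y}+\frac\lambda L\big(\log^2X+\log^2Y\big),$$
where $\Lambda=\Lambda_0e^{C_1t}$ and $\lambda=(6M+4)e^{C_2t}$.

The second and third terms of $W_t$ impose $n\approx N$ at critical points. The last three control the regularization. The growth of $\Lambda$ and $\lambda$ will absorb error terms.

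## 4. The estimate at critical points

**Proposition 2.** *Given $T,\delta>0$, there is $C_1\ge0$ with the following property. For every sufficiently large $\Lambda_0$ there is $C_2\ge0$ such that, for all sufficiently small $\varepsilon$,*
$$(\partial_tS_t)(\Psi)\ge8\pi-\delta$$
*whenever $0\le t\le T$ and $\Psi\in H^1$ is a critical point of $S_t$.*

In the proof, $C$ depends only on $c$ and the reference family on $[0,T]$. The constant $C_*$ may also depend on $\Lambda_0,C_1$, and $C'$ may in addition depend on $C_2$. None depends on $\varepsilon$ or $\Psi$.

### Step 1. The equations

A critical point satisfies
$$\bar D\varphi=\frac BY\bar\chi,\qquad\bar D\chi=-\frac AX\bar\varphi,\tag{5}$$
where, with $G=\Lambda ms(v)+cn$,
$$A=\frac{G-q}2-\frac{\sqrt{\varepsilon X}}2-\frac{2\lambda\log X}L,\qquad B=\frac{G+q}2-\frac{\sqrt{\varepsilon Y}}2-\frac{2\lambda\log Y}L.$$
For every $\Psi$, the right sides of (5) obey
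$$\frac{|B||\chi|}Y\le\tfrac12|\varphi|+C_*\lambda\varepsilon^{-1/2},\qquad\frac{|A||\varphi|}X\le\tfrac12|\chi|+C_*\lambda\varepsilon^{-1/2}.\tag{6}$$
Since $\|\bar D\varphi\|_2\ge\|\varphi\|_2$, elliptic estimates show that a critical point has $\|\Psi\|_\infty\le C_*\lambda\varepsilon^{-1/2}$ and lies in $W^{2,p}$ for all $p<\infty$.

Put $\xi=\varphi\cdot\chi$. By (5),
$$\bar D\xi=q':=B(1-\varepsilon/Y)-A(1-\varepsilon/X)$$
is real. The sphere has no nonzero holomorphic 1-forms, so $\xi=D\tau'$ for a real function $\tau'$ with $\Delta\tau'=q'$. We give $\tau'$ the same mean as $\tau$.

Set
$$r=\frac{1+|\log X|+|\log Y|}L,\qquad\Pi=\frac1L\int(\log^2X+\log^2Y).$$
Then $r\le C'$ and $\int r\le L\int r^2\le C(\Pi+1/L)$. Distinguishing whether $|\log X|$ and $|\log Y|$ exceed $L/2$, and using $n\varepsilon/Y\le\sqrt{\varepsilon X}$ and its counterpart, we get
$$(1+G)\Big(\frac\varepsilon X+\frac\varepsilon Y\Big)+\sqrt{\varepsilon X}+\sqrt{\varepsilon Y}+|A+B-G|+|B-A-q|+|q'-q|\le C_*\lambda r.\tag{7}$$

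### Step 2. A Bochner inequality

Let $\Phi$ be a nowhere zero section of $\mathsf K^{1/2}\otimes\mathbb C^k$. Put $p=\langle\bar D\Phi,\Phi\rangle/|\Phi|^2$ and $p'=\langle D\Phi,\Phi\rangle/|\Phi|^2$, so that $D\log|\Phi|^2=p'+\bar p$. Computing $Dp-\bar Dp'$ with the commutation rule gives
$$\Delta\log|\Phi|^2=1+2\operatorname{Re}Dp+\frac{|(D\Phi)^\perp|^2-|(\bar D\Phi)^\perp|^2}{|\Phi|^2},\tag{8}$$
where $\perp$ is the Hermitian projection orthogonal to $\Phi$.

Apply this to $\Phi_+=(\varphi,\sqrt\varepsilon\,\mathbf e,0)$ and $\Phi_-=(\chi,0,\sqrt\varepsilon\,\mathbf e)$. Their squared lengths are $X$ and $Y$, and $\Phi_+\cdot\Phi_-=\xi$. Put $w^2=n^2-|\xi|^2>0$. By (5),
$$p_+=\frac{B\bar\xi}{n^2},\quad p_-=-\frac{A\bar\xi}{n^2},\quad\frac{|(\bar D\Phi_+)^\perp|^2}X\le\frac{B^2w^2}{n^4}+\frac\varepsilon X,\quad\frac{|(\bar D\Phi_-)^\perp|^2}Y\le\frac{A^2w^2}{n^4}+\frac\varepsilon Y.$$
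Let $\sigma_\pm=(D\Phi_\pm)^\perp\cdot\Phi_\mp$. The part of $\bar\Phi_\mp$ orthogonal to $\Phi_\pm$ has squared length $w^2/|\Phi_\pm|^2$, so
$$|\sigma_\pm|^2\le w^2|(D\Phi_\pm)^\perp|^2/|\Phi_\pm|^2.$$
Put $\sigma=\sigma_+-\sigma_-$ and $\eta=\sigma_++\sigma_-$. From $D\Phi_\pm=p_\pm'\Phi_\pm+(D\Phi_\pm)^\perp$ we obtain
$$\chi\cdot D\varphi-\varphi\cdot D\chi=\sigma+2\xi D\theta-\frac{(A+B)\xi^2}{n^2},\qquad\eta=D\xi-\xi D\log n^2+\frac{(B-A)\xi^2}{n^2}.\tag{9}$$
Adding the two identities (8) gives
$$\frac{|\sigma|^2+|\eta|^2}{2w^2}\le\Delta\log n^2-2-2\operatorname{div}\frac{(B-A)\nabla\tau'}{n^2}+\frac{(A^2+B^2)w^2}{n^4}+\frac\varepsilon X+\frac\varepsilon Y.\tag{10}$$
Multiply by $n^2$ and integrate. We have $w\le n$, $|\nabla\tau'|\le n$, $A^2+B^2\le n^2+C'$, and $|B-A|+\varepsilon(X+Y)\le C'$. It follows that
$$\|\sigma\|_2+\|\eta\|_2+\|n\|_{H^1}\le C'.\tag{11}$$

### Step 3. The time derivative

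Since $\Psi$ is critical, we may compute $\partial_tS_t$ while also varying $\Psi$ by
$$\dot\Psi=\nabla_U\Psi+\tfrac14(DU)\Psi.$$
Use $\nabla_U=\frac12(UD+\bar U\bar D)$ and the identity
$$2(D\chi\cdot\bar D\varphi-D\varphi\cdot\bar D\chi)=D(\chi\cdot\bar D\varphi-\varphi\cdot\bar D\chi)-\bar D(\chi\cdot D\varphi-\varphi\cdot D\chi).$$
Integration by parts, (2) and (9) give
$$\dot Q=-\operatorname{Re}\int\mu\Big(\sigma+2\xi D\theta-\frac{(A+B)\xi^2}{n^2}\Big).$$
Also $(\log X)^{\textstyle\cdot}=U\log X+\frac12\operatorname{div}U+O(\varepsilon/X)$, and likewise for $Y$. We now differentiate $\int W_t$, omitting errors that (7) bounds by $C_*\lambda\int r$.

*The first term* contributes
$$\int\theta\,\Delta(U\tau)+(U\theta)\Delta\tau=-\int(\mathcal L_Ug_0)^\circ(\nabla\theta,\nabla\tau)=2\operatorname{Re}\int\mu\,D\theta\,D\tau,$$
where $\circ$ denotes the trace-free part. Its sum with the $D\theta$ term of $\dot Q$ satisfies
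$$\Big|2\operatorname{Re}\int\mu\,D\theta\,D(\tau-\tau')\Big|\le C\|\theta\|_2\|q-q'\|_2\le C_*\lambda L\int r^2.$$

*The second and third terms* have $v$-derivative $-G$. By (2),
$$\dot v=Uv-\frac{h\rho^2-2\operatorname{Re}\mu(D\tau)^2}{2N^2}+O\Big(\frac\varepsilon X+\frac\varepsilon Y\Big).$$
After integrating the $Uv$ part by parts, their contribution is at least
$$\int G\,\frac{h\rho^2-2\operatorname{Re}\mu(D\tau)^2}{2N^2}+(C_1-C)\Lambda mf(v)-C|e^v-1|.$$

*The last three terms* contribute at least $(C_2-C)\lambda\Pi$, again after integrating the derivative along $U$ by parts.

Choose $C_1$ large. For a given $\Lambda_0$, choose $C_2$ large enough to absorb $C_*\lambda\Pi$. Then
$$\partial_tS_t\ge I+\Pi-C'/L,\tag{12}$$
where
$$I=\int-\operatorname{Re}\mu\sigma+G\Big[\frac{h\rho^2}{2N^2}+\operatorname{Re}\mu\Big(\frac{\xi^2}{n^2}-\frac{(D\tau)^2}{N^2}\Big)\Big]+\Lambda mf(v)-C|e^v-1|.$$

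### Step 4. The limit $\varepsilon\to0$

Suppose there are critical points with $\varepsilon\to0$ and $\partial_tS_t<8\pi-\delta$. By (11), $I\ge-C'$, so (12) bounds $\Pi$. Hence $r\to0$ in every $L^p$, $p<\infty$.

Pass to a subsequence along which the times converge, $n$ converges weakly in $H^1$ and almost everywhere, and $\sigma,\eta$ converge weakly in $L^2$. We keep the same letters for the limits. By (7), $\tau'\to\tau$ in $W^{2,p}$. So in the limit $\xi=D\tau$ and $n\ge|\nabla\tau|$. By Fatou's lemma for $f(v)$, the limit satisfies
$$I\le8\pi-\delta.\tag{13}$$

Put $\eta[n]=D\xi-\xi D\log n^2+q\xi^2/n^2$ and
$$\mathcal K[n]=2-\Delta\log n^2+2\operatorname{div}\frac{q\nabla\tau}{n^2}+\frac{|\eta[n]|^2}{2w^2}-\frac{q^2w^2}{2n^4}.$$
Away from the finitely many critical points of $\tau$, the functions $n$ are locally bounded below along the sequence. The function $|\sigma|^2/w^2$ is convex in $(\sigma,w^2)$; where $w=0$ we use its lower semicontinuous extension. So (10) passes to the limit and gives, in distributions away from those points,
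$$\frac{|\sigma|^2}{2w^2}+\mathcal K[n]\le\frac{G^2w^2}{2n^4}.\tag{14}$$

We may test (14) on the whole sphere with any bounded $u\in H^1$ satisfying $0\le u\le C'n^2$ and $|\nabla u|\le C'n(1+|\nabla n|)$. To see this, use cutoffs $\zeta$ around the critical points with $\|\nabla\zeta\|_2\to0$. The resulting error is at most $C'\int|\nabla\zeta|(1+|\nabla n|)$. We write $\langle\mathcal K[n],u\rangle$ for the pairing, with the two divergence terms integrated by parts.

### Step 5. Gauss–Bonnet gives $n\le N$

For smooth $n>|\nabla\tau|$,
$$\frac n{2w}\mathcal K[n]\,dA_{g_0}\ \text{ is the curvature form of }\ \hat g_v:=w^2g_0+d\tau^2.\tag{15}$$
Indeed, write the constant $2$ in $\mathcal K$ as twice the background curvature $K$. The form is then independent of the conformal background when $n^2,w^2,q$ are treated as area densities. So we may take $w=1$ and $n^2=1+|\nabla\tau|^2$. Then $\eta[n]=D^2\tau/n^2$, and the last two terms of $\mathcal K$ sum to $-2\det\nabla^2\tau/n^4$. By Bochner's formula, the two divergence terms sum to $-2K|\nabla\tau|^2/n^2+4\det\nabla^2\tau/n^4$. Thus
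$$\tfrac12\mathcal K=K/n^2+\det\nabla^2\tau/n^4,$$
which is the Gauss curvature of the graph metric. This proves (15). In particular $\mathcal K[N]=2\rho J/N$.

For a constant $y\ge0$, let $J^y$ be the curvature density of $\hat g_y$. Choose $y_1>0$ and $J_*>c^2/4$ with $J^y\ge J_*$ for $0\le y\le y_1$. Let $\beta$ be smooth and nondecreasing, zero on $(-\infty,0]$, positive on $(0,\infty)$, and constant on $[y_1,\infty)$. Take $u=n\beta(v)/(2w)$, extended by zero where $v\le0$. We claim
$$\langle\mathcal K[n],u\rangle\ge J_*\int\beta(v).\tag{16}$$

Both sides depend only on $v_+=\max(v,0)$. They are continuous in $v_+\in H^1$, since the integrands are polynomials of degree at most two in $\nabla v_+$ with bounded continuous coefficients. So assume $v\ge0$ is smooth.

Let $y\in(0,y_1)$ be a regular value. The metrics $\hat g_v$ and $\hat g_y$ agree along $\partial\{v>y\}$, and $\hat g_v\ge\hat g_y$ inside. Hence the geodesic curvature of this boundary is no larger for $\hat g_v$ than for $\hat g_y$. By Gauss–Bonnet, the total curvature of $\hat g_v$ on $\{v>y\}$ is at least $J_*|\{v>y\}|$. Integrating against $\beta'(y)\,dy$ proves (16).

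On $\{v>0\}$ we have $G=cn$, so (14) gives $\langle\mathcal K[n],u\rangle\le\frac{c^2}4\int\beta(v)$. With (16), this forces $v\le0$ almost everywhere. Hence $n\le N$ and $w\le\rho$.

### Step 6. The sharp lower bound

Take $\Lambda_0$ so large that $\Lambda m\ge cN$, and test (14) with
$$u=\frac{hn^2}{2G}.$$
Use $-\operatorname{Re}\mu\sigma\ge-u|\sigma|^2/(2w^2)-w^2|\mu|^2/(2u)$, and put
$$d=\frac{\rho^2}{N^2}-\frac{w^2}{n^2}=|\xi|^2(n^{-2}-N^{-2})\ge0.$$
The integral of the first two terms of $I$ is then at least
$$\langle\mathcal K[n],u\rangle+\int G\Big[\frac{h\rho^2}{2N^2}-|\mu|d-\Big(\frac{\rho^2}{N^2}-d\Big)\Big(\frac h4+\frac{|\mu|^2}h\Big)\Big]\ge\langle\mathcal K[n],u\rangle+\int\frac{JG}m,\tag{17}$$
because $h/4+|\mu|^2/h\ge|\mu|$.

Next we compare $\mathcal K[n]$ with $\mathcal K[N]$. Regard $u$ as a function of the point and of $v\le0$. Direct differentiation gives
$$\frac{\Lambda m}Gu\le u_v\le\frac{5\Lambda m}Gu,\qquad|\nabla u-u_v\nabla v|\le Cu.$$
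Put $\omega=e^{-2v}-1$. Then $\omega e^{2v}\le2s(v)\le2G/(\Lambda m)$. Since $u\le Ce^{2v}/G$, it follows that
$$u^2/u_v+\omega^2e^{2v}u_v+u\omega\le C/\Lambda.$$
Moreover $|\nabla\tau|\le Ne^v$, $w\le\rho$, $w^2/n^2\le\rho^2/N^2$, and $|\eta[n]-\eta[N]|\le C(|\nabla v|+\omega)$. So the integrand of $\langle\mathcal K[n]-\mathcal K[N],u\rangle$ is at least
$$2u_v|\nabla v|^2-Cu|\nabla v|-C\omega e^vu_v|\nabla v|-Cu\omega\ge-C/\Lambda.$$

Finally $u\mathcal K[N]=e^{2v}Jm/G$. Using (17), the inequality $G/m+e^{2v}m/G\ge2e^v\ge2-2|v|$, and (4), we obtain
$$I\ge\int\big(2J+\Lambda mf(v)-C|v|\big)-\frac C\Lambda\ge8\pi-\frac C{\Lambda_0}.$$
The constant does not depend on $\Lambda_0$. For large $\Lambda_0$ this contradicts (13), and Proposition 2 follows. ∎

## 5. Linking and the proof of Theorem C

Fix a large $T$ and a small $\delta>0$. We then choose, in order, $\Lambda_0$ large, $C_2$ as in Proposition 2, $\varepsilon$ small, and an integer $j$ large. Write $x,y$ for the squared lengths of the two components of $\Psi$.

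Decompose $\varphi=z_+\mathbf e+V_+\bar{\mathbf e}'$ and $\chi=z_-\mathbf e'+V_-\bar{\mathbf e}$, where $z_\pm$ are functions and $V_\pm$ are sections of $\mathsf K$. Then
$$Q=2\operatorname{Re}\int\big(z_+z_-+V_-\bar Dz_+-V_+\bar Dz_-\big).\tag{18}$$
Let $\mathcal P_j$ be the space of complex spherical harmonics of degree at most $j$, of dimension $d_j$. Let $E_j^\pm$ be the spaces of $\varphi$, respectively $\chi$, with $z_\pm\in\mathcal P_j$ and $V_\pm\in D\mathcal P_j$. Each has complex dimension $2d_j-1$, and $\varphi\mapsto\overline{\bar D\varphi}$ interchanges them bijectively. Put $E_j=E_j^+\oplus E_j^-$, and let $\pi_j$ denote the $L^2$ projections.

### A set on which $S_0$ is large

Define an antilinear isomorphism $\mathcal T:E_j^-\to E_j^+$ by $\overline{\bar D\mathcal T\chi}=\pi_j(\varkappa b\chi)$. Then $Q(\mathcal T\chi,\chi)=2\varkappa\int b|\chi|^2$.

Since $\bar D^{-1}$ is compact, inserting the projection changes it by $o(1)$ in operator norm. So (S) for $(\varkappa^2a,\varkappa^2b)$ gives $\int a|\mathcal T\chi|^2\le\int b|\chi|^2$ for large $j$. Hence, on the image of
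$$\Gamma:E_j^-\times(0,\infty)\to E_j,\qquad\Gamma(\chi,\kappa)=(\mathcal T\chi,\kappa\chi),$$
we have
$$Q\ge\varkappa\int(\kappa ax+\kappa^{-1}by).\tag{19}$$
Let $\mathcal O=\{\varphi\equiv0\}\cup\{\chi\equiv0\}\subset E_j$.

**Lemma 3.** *On the image of $\Gamma$, $S_0\ge\mathcal H-\delta$. On $\mathcal O$, $S_t\ge L$ for all $t\in[0,T]$.*

*Proof.* Let $\ell=\max(|\log X|,|\log Y|)$. Since $n\le\sqrt{xy}+\sqrt{\varepsilon X}+\sqrt{\varepsilon Y}$,
$$W_t+c\sqrt{xy}\ge-M\ell+\lambda\ell^2/L.\tag{20}$$
The right side is at least $(M+1)L$ wherever $\ell\ge L/2$. This proves the second claim.

For the first, let $\mathcal I=\varkappa(\kappa ax+\kappa^{-1}by)+W_0$, so that $S_0\ge\int\mathcal I$. Since $c\sqrt{xy}\le\frac12(\kappa ax+\kappa^{-1}by)$, we have $\mathcal I\ge(M+1)L$ where $\ell\ge L/2$. At the other points, $\varkappa x\ge X\ge e^{-L/2}$ and $\varkappa y\ge Y\ge e^{-L/2}$ for large $L$.

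If $|\log\kappa|>L$, then at those other points $\mathcal I\ge\mathrm{const}\cdot e^{L/2}-ML\ge L$. The claim follows in this case.

Suppose $|\log\kappa|\le L$. Let $F(n)=\min_\theta[n(ae^\theta+be^{-\theta})+q\theta]$, so $F'(n)=\sqrt{4ab+q^2/n^2}$. Thus $F'\ge c$, and $nF'$ is bounded for $n\le N$. Where $\ell<L/2$, (4) gives
$$\mathcal I\ge F(n)-q\log\kappa+\Lambda_0mf(v)-c(n-N)\ge F(N)-q\log\kappa-C/\Lambda_0,$$
with $C$ depending only on the data at $t=0$. The final lower bound also holds where $\ell\ge L/2$, once $L\ge\max F(N)$. Now integrate, using $\int q=0$ and $\int F(N)=\mathcal H$. ∎

### A set on which $S_T$ is small

Approximate $\sqrt{N_T}$ from above in $C^1$ by a positive finite sum $Z$ of spherical harmonics. By (3), we can arrange
$$N_T\le Z^2\le C_0T,\qquad|\nabla\log Z|\le C_0/T,\qquad2\int Z^2\le\mathcal R+8\pi T+C_0/T.$$
Here and below $C_0$ is independent of $T,\delta$ and the later choices. For $j\ge\deg Z$, consider the affine subspace
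$$\mathcal A=\{\Psi\in E_j:\ z_+=Z,\ z_-=(1+ip)Z\text{ for some }p\in\mathbb R\}.$$
It is disjoint from $\mathcal O$.

**Lemma 4.** *On $\mathcal A$, $S_T\le\mathcal R+8\pi T+C_0/T+\delta$. Moreover $S_t\to-\infty$ at infinity in $\mathcal A$, uniformly for $t\in[0,T]$.*

*Proof.* On $\mathcal A$ put $R=\sqrt{xy}/Z^2\ge1$. Then $n\ge Z^2R$ and $|\theta|\le\log R\le R-1$. Also
$$|V_-|^2+(1+p^2)|V_+|^2\le Z^2(R^2-1).$$
So the integrand of $Q$ in (18) is at most $2Z^2+3|\nabla\log Z|Z^2\sqrt{R^2-1}$. Since $Z^2\le x,y\le Z^2R^2$, the last three terms of $W_t$ are at most $o(1)R$ as $\varepsilon\to0$, uniformly in $j$.

At $t=T$ we have $n\ge Z^2\ge N$, so $f(v)=0$. The integrand of $S_T$ is therefore at most
$$2Z^2+Z^2\Big[\frac{C_0}T\sqrt{R^2-1}+\frac{C_0}T(R-1)-c(R-1)\Big]+o(1)R.$$
Use $\sqrt{R^2-1}\le(R-1)+\sqrt{2(R-1)}$. For large $T$ and then small $\varepsilon$, the expression above is at most
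$$2Z^2+C_0/T+o(1)-\tfrac c4Z^2(R-1).$$
This proves the first claim. For other $t$, the same bound holds up to an additive constant independent of $\Psi$. Finally, $\int R\to\infty$ at infinity in the finite-dimensional space $\mathcal A$. ∎

### The two sets are linked

**Lemma 5.** *$\Gamma$ meets $\mathcal A$ exactly once, and transversally.*

*Proof.* The domain of $\Gamma$ has real dimension $4d_j-1$, which is the codimension of $\mathcal A$. Let $\mathcal V$ be the complex space of $\chi\in E_j^-$ such that $z_+(\mathcal T\chi)=p_+Z$ and $z_-(\chi)=p_-Z$ for some constants $p_\pm$. Counting equations gives $\dim\mathcal V\ge1$.

For $\chi\in\mathcal V$ and $\Psi=(\mathcal T\chi,\chi)$, the two derivative terms in (18) contribute at most
$$2\int|\nabla\log Z|\sqrt{xy}\le\tfrac12\int(ax+by)$$
when $T$ is large. By (19), $\operatorname{Re}(p_+p_-)>0$ unless $\chi=0$. Hence $\dim\mathcal V=1$. There is exactly one $\chi\in\mathcal V$ with $p_+=1$, and then exactly one $\kappa>0$ with $\kappa\operatorname{Re}p_-=1$.

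If $d\Gamma(\dot\chi,\dot\kappa)$ is tangent to $\mathcal A$ at this point, then $\dot\chi\in\mathcal V$ and $p_+(\dot\chi)=0$. So $\dot\chi=0$, and then $\dot\kappa=0$. ∎

### The deformation

Let $\nabla_jS_t$ be the $L^2$ gradient of $S_t|_{E_j}$. We claim that for large $j$,
$$\partial_tS_t+j\|\nabla_jS_t\|_2^2>8\pi-2\delta\qquad\text{on }[0,T]\times E_j.\tag{21}$$
With constants that may now depend on $\varepsilon$ but not on $j$, (6) gives
$$\|\nabla_jS_t\|_2\ge\|\bar D\Psi\|_2-\mathrm{const},$$
and clearly $|\partial_tS_t|\le\mathrm{const}\,(1+\|\Psi\|_2^2)$. So a sequence violating (21) with $j\to\infty$ is bounded in $H^1$, and its gradients tend to zero. A subsequence converges in $L^2$ to a critical point of some $S_t$ with $\partial_tS_t\le8\pi-2\delta$. This contradicts Proposition 2.

Put $l(t)=\mathcal H-\delta+(8\pi-2\delta)t$, and take $L>l(T)+2$. Let $\zeta$ be a smooth cutoff equal to $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Let $\mathcal F_t$ be the flow on $E_j$ of
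$$\dot\Psi=j\,\zeta\big(S_t(\Psi)-l(t)\big)\,\nabla_jS_t(\Psi).$$
The vector field is smooth with linear growth, so each $\mathcal F_t$ is a diffeomorphism. By Lemma 3 it fixes $\mathcal O$ pointwise. By Lemma 3 and (21),
$$S_t\circ\mathcal F_t\circ\Gamma\ge l(t)\qquad(0\le t\le T).\tag{22}$$

By (22) and Lemma 4, all intersections of $\mathcal F_t\circ\Gamma$ with $\mathcal A$ lie in one compact subset of $\mathcal A$. Their preimages under the maps $\mathcal F_t$ lie in a compact subset of $E_j\setminus\mathcal O$. The preimage of that set under $\Gamma$ is compact. So the mod 2 intersection number of $\mathcal F_t\circ\Gamma$ with $\mathcal A$ is defined and independent of $t$. By Lemma 5 it equals one.

At an intersection point for $t=T$, (22) and Lemma 4 give
$$\mathcal H-\delta+(8\pi-2\delta)T\le\mathcal R+8\pi T+C_0/T+\delta.$$
Let $\delta\to0$ and then $T\to\infty$. This proves Theorem C, and with it the inequality in Theorem A. ∎

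## 6. The equality case

Return to the metric $\gamma$ and the functions $a,b$ of §2. Suppose the energy vanishes. After changing the sign of $\tau$, Theorem C says that $(a,b)$ maximizes $\mathcal H(\cdot,\cdot,\tau)$ among positive pairs satisfying (S).

Condition (S) says that the lowest eigenvalue
$$\lambda_1(a,b)=\inf_\varphi\frac{\int|\bar D\varphi|^2/b}{\int a|\varphi|^2}$$
is at least $1$. Since $\mathcal H$ is strictly increasing in $(a,b)$, we have $\lambda_1=1$.

Suppose the eigenspace has complex dimension one, spanned by $\varphi$. Put $\chi=\overline{\bar D\varphi}/b$, so that $\bar D\chi=-a\bar\varphi$. Then $\lambda_1$ is differentiable at $(a,b)$, and its differential is a negative multiple of $\int(|\varphi|^2\dot a+|\chi|^2\dot b)$. The differential of $\mathcal H$ is $\int N(e^\theta\dot a+e^{-\theta}\dot b)$, where the minimizing $\theta$ satisfies $N(be^{-\theta}-ae^\theta)=\Delta\tau$. By the Lagrange multiplier rule, we may scale $\varphi$ so that
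$$|\varphi|^2=Ne^\theta,\qquad|\chi|^2=Ne^{-\theta}.$$
Then $\bar D(\varphi\chi)=b|\chi|^2-a|\varphi|^2=\Delta\tau$, so $\varphi\chi=D\tau$. This gives $N=|\varphi||\chi|=|\nabla\tau|$, which is impossible.

The eigenspace therefore has dimension at least two. Lemma 1 completes the proof of Theorem A. ∎

## 7. Proof of Theorem B

Let $g_e$ be the Euclidean metric. Let $\Sigma=\partial\Omega$, with second fundamental form $\mathrm{II}$.

Take a harmonic function $u$ on $\Omega$ and a vector field $\mathcal X$ with boundary value $\phi\nu+V$, where $V$ is tangent to $\Sigma$. Assume
$$2\phi\,\mathrm{II}+\mathcal L_V\gamma=-4u\gamma\qquad\text{on }\Sigma.\tag{23}$$
Then $\dot g=\mathcal L_{\mathcal X}g_e+4ug_e$ vanishes on $T\Sigma$ and has zero linearized scalar curvature. For small $t$, make $g_e+t\dot g$ scalar-flat by a conformal factor equal to $1$ on $\Sigma$. This gives a smooth path $g_t$ with boundary metric $\gamma$ and initial velocity $\dot g$.

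Let $F(t)=\int_\Sigma H_{g_t}$. The first variation formula [MST, §2] reads
$$2F'(t)=-\int_\Omega\langle\operatorname{Ric}_{g_t},\partial_tg_t\rangle.$$
So $F'(0)=0$. The linearized Ricci tensor is $-2\nabla^2u$, which is trace-free and divergence-free. Hence
$$\tfrac12F''(0)=\int_\Sigma\nabla^2u(\nu,\mathcal X)=\int_\Sigma\nabla\phi\cdot\nabla u-(H\phi+\operatorname{div}V)\partial_\nu u-\mathrm{II}(V,\nabla u),$$
with tangential gradients on the right. By (23), the middle term integrates to $4\int_\Omega|du|^2\ge0$. Thus
$$\tfrac12F''(0)\ge\int_\Sigma\nabla\phi\cdot\nabla u-\mathrm{II}(V,\nabla u).\tag{24}$$

Since $\Omega$ is connected and not convex, $\mathrm{II}$ has a negative direction somewhere. Near that point choose a function $s$ with $ds\ne0$ such that $\kappa=\mathrm{II}(e,e)<0$ for the unit vectors $e\perp\nabla s$. Since $\mathrm{II}-\kappa\gamma$ vanishes on $(e,e)$, there is a local 1-form $\omega$ with
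$$2(\mathrm{II}-\kappa\gamma)=-(ds\otimes\omega+\omega\otimes ds).$$
Let $\zeta\not\equiv0$ be a cutoff supported there. For large $j$, set $\phi_0=\zeta\cos(js)$ and $V_0=j^{-1}\zeta\sin(js)\,\omega^\sharp$. Then
$$2\phi_0\mathrm{II}+\mathcal L_{V_0}\gamma=2\kappa\phi_0\gamma+\mathcal E,\qquad\|\mathcal E\|_{L^2}=O(1/j),\quad\|\mathcal E\|_{H^1}=O(1).$$

It remains to remove the trace-free part of the error. The operator $V\mapsto(\mathcal L_V\gamma)^\circ$ is elliptic. Its cokernel is spanned by finitely many trace-free, divergence-free tensors $T_i$, and
$$\int\langle\mathcal E,T_i\rangle=2\int\phi_0\langle\mathrm{II},T_i\rangle=O(1/j).$$
The linear map $\phi\mapsto(\int\phi\langle\mathrm{II},T_i\rangle)_i$ has a right inverse on its image. So there is $\phi_1=O(1/j)$, in a fixed finite-dimensional space of smooth functions, such that $\mathcal E+2\phi_1\mathrm{II}$ is orthogonal to every $T_i$. Solve
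$$(\mathcal L_{V_1}\gamma)^\circ=-(\mathcal E+2\phi_1\mathrm{II})^\circ,\qquad\|V_1\|_{H^1}=O(1/j),\quad\|V_1\|_{H^2}=O(1).$$

Now $\phi=\phi_0+\phi_1$ and $V=V_0+V_1$ satisfy (23) for a boundary function $u$ with $\|u+\frac12\kappa\phi_0\|_{H^1(\Sigma)}=O(1)$. Extend $u$ harmonically. By (24),
$$\tfrac12F''(0)\ge\frac{j^2}4\int_\Sigma|\kappa|\,\zeta^2|\nabla s|^2-O(j)>0$$
for large $j$. Fixing such a $j$, we get $F(t)>F(0)$ for all small $t\ne0$. ∎
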